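\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fR}{\mathfrak R}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\bu}{\bm u}
\newcommand{\be}{\bm e}
\newcommand{\bfP}{\mathbf P}
\newcommand{\bfD}{\mathbf D}
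\newcommand{\ri}{\mathrm i}
\newcommand{\wt}{\widetilde}
\newcommand{\oOmega}{\overline\Omega}
\newcommand{\msc}{m_{\rm sc}}
\newcommand{\qq}[1]{[\![#1]\!]}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pl}{\preccurlyeq}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\oo}{o}

\title{Gaussian Waves Throughout the Spectrum of Random Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, with high probability, all nontrivial eigenvectors of a random $d$-regular graph of fixed degree $d\geq3$ are locally close to independent Gaussian waves of variance one. Every fixed joint moment of their entries on a ball of fixed radius, averaged over the position of the ball, equals its Gaussian value up to an error $N^{-1/2+\varepsilon}$. The estimate is simultaneous in the eigenvectors, with no restriction on their eigenvalues, and the exponent $1/2$ is optimal. Earlier results of this kind covered finitely many extreme eigenvectors without a rate, or compact subsets of the bulk with an unspecified small exponent. The proof resamples two independent neighborhoods at once, and shows that the Green's function is almost invariant under the rotations that mix them.
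\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Berry \cite{Berry} predicted that an eigenfunction of a chaotic system, viewed near a random point, looks like a Gaussian random field. For a large random $d$-regular graph, the corresponding field is the \emph{Gaussian wave} on the infinite $d$-regular tree, proposed and constructed by Elon \cite{Elon1,Elon2}. Backhausz and Szegedy \cite{BS} proved that every almost eigenvector orthogonal to the constants is locally close to a Gaussian wave with some variance $\sigma^2\in[0,1]$. Dembo and McKenzie \cite{DM} extended their entropy method to other graph models. These results allow part or all of the $\ell^2$ mass to escape to a small set of vertices.

For true eigenvectors, the value $\sigma^2=1$ is known in two regimes. At the edge, He, Huang and Yau \cite{HHY} showed that any fixed number of extreme eigenvectors converge in law to independent Gaussian waves of variance one, independently of the extreme eigenvalues. No rate is given there. In the bulk, eigenvector estimates are the input to two recent proofs of eigenvalue universality. The preprint \cite[Proposition 3.1]{OAI} shows that all fixed moments on a random edge are within $N^{-c}$ of their Gaussian values, for eigenvalues within $N^{-1+\oo(1)}$ of a fixed bulk energy. He, Huang and Wang \cite[Theorem 1.2 and Corollary 1.3]{HHW} obtain an error $N^{-\chi}$ for fourth moments on a random star, for eigenvalues in a compact subset of the bulk. They also prove joint convergence in law when these eigenvalues are close to each other. Both proofs refine the entropy method, and the exponents $c,\chi>0$ are not specified. These theorems leave out the eigenvectors between the bulk and the edge, such as the one with index $\lfloor\sqrt N\rfloor$, and they do not determine the size of the error.

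Here we treat the whole spectrum at once and find the optimal exponent. The result holds for moments of any fixed order, on balls of any fixed radius, and for eigenvectors at arbitrary energies. The only spectral input is the local law of Huang and Yau \cite{HY}.

For Wigner matrices, normality of eigenvector entries was proved in \cite{KY,TV,BY}, and for sparse graphs of growing degree in \cite{BHYev}. Those arguments compare the matrix with one that has a Gaussian component. Ours uses no such comparison, and no entropy inequality.

\subsection{Main Results}

Fix $d\geq3$ and put $q=d-1$. Let $\cG$ be a uniformly random simple $d$-regular graph on $\qq N=\{1,\dots,N\}$, with $dN$ even, and let $A$ be its adjacency matrix. The eigenvalues of $H=A/\sqrt q$ are $\lambda_1=d/\sqrt q\geq\lambda_2\geq\dots\geq\lambda_N$. An \emph{eigenbasis} is a real orthonormal basis with $H\bu_s=\lambda_s\bu_s$ and $\bu_1=\bm1/\sqrt N$.

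Let $\cX$ be the infinite $d$-regular tree with root $o$, and let $\cB_r$ be the ball of radius $r$ around $o$. For $|\lambda|\leq d/\sqrt q$, the Gaussian wave with eigenvalue $\lambda$ is the centered Gaussian process on $\cX$ with covariance $\rho_\lambda(\dist(x,y))$, where
\begin{equation}\label{e:rho}
\rho_\lambda(0)=1,\qquad d\rho_\lambda(1)=\sqrt q\lambda,\qquad \rho_\lambda(n-1)+q\rho_\lambda(n+1)=\sqrt q\lambda\rho_\lambda(n)\quad(n\geq1).
\end{equation}
It exists for all such $\lambda$ by \cite{Elon2}. Given the graph, we let $\Psi_2,\dots,\Psi_N$ be independent Gaussian waves with eigenvalues $\lambda_2,\dots,\lambda_N$.

We view the graph from a random vertex by means of a \emph{random covering} $\varphi:\cX\to\cG$. The vertex $\varphi(o)$ is uniform, and the neighbors of $o$ are sent to those of $\varphi(o)$ by a uniform bijection. Recursively, the $q$ children of each further vertex $x$ are sent to the $q$ remaining neighbors of $\varphi(x)$ by a uniform bijection. If the radius-$r$ ball around $\varphi(o)$ is a tree, then $\varphi$ identifies it with $\cB_r$. We write $\av{\cdot}$ for the average over coverings, with the graph held fixed.

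\begin{theorem}\label{t:main}
Fix $d\geq3$, integers $m,r\geq1$, and $\varepsilon>0$. For $N$ large enough, the following holds with probability at least $1-N^{-1+\varepsilon}$. For every eigenbasis, every $k\leq m$, all $s_1,\dots,s_k\in\{2,\dots,N\}$ and all $x_1,\dots,x_k\in\cB_r$, with repetitions allowed,
\begin{equation}\label{e:main}
\Bigg|\Big\langle\prod_{j=1}^k\sqrt N\,\bu_{s_j}(\varphi(x_j))\Big\rangle-\bE_\Psi\Big[\prod_{j=1}^k\Psi_{s_j}(x_j)\Big]\Bigg|\leq N^{-1/2+\varepsilon}.
\end{equation}
\end{theorem}

For example, every nontrivial eigenvector has inverse participation ratio
\[
N\sum_{i=1}^N\bu_s(i)^4=3+\OO(N^{-1/2+\varepsilon}).
\]
For the average over the spectrum, the value $3$ was observed numerically in \cite{CD}. The exponent in \eqref{e:main} cannot be improved at any order $k\geq3$, on any graph.

\begin{proposition}\label{p:optimal}
Fix $k\geq3$ and take $x_1=\dots=x_k=o$. For every $d$-regular graph and every eigenbasis, the root mean square of the left side of \eqref{e:main} over $(s_1,\dots,s_k)\in\{2,\dots,N\}^k$ is $(1+\oo(1))N^{-1/2}$.
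\end{proposition}

We next state the consequences for convergence in law. For distinct indices $\bm s=(s_1,\dots,s_k)$ in $\{2,\dots,N\}$, put
\[
X_{\bm s}=\big(\sqrt N\,\bu_{s_j}(\varphi(x))\big)_{j\in\qq k,\,x\in\cB_r}.
\]
Let $\nu_{\bm s}$ be its law given the graph and the eigenbasis. Let $\gamma_{\bm s}$ be the law of $(\Psi_{s_j}(x))_{j,x}$ given the graph, which depends only on $\lambda_{s_1},\dots,\lambda_{s_k}$. The Wasserstein distance of order $p$ is denoted by $W_p$.

\begin{corollary}\label{c:wave}
Fix $d\geq3$, $k,r,p\geq1$ and $\delta,\varepsilon>0$. For $N$ large enough, with probability at least $1-N^{-1+\varepsilon}$, we have $W_p(\nu_{\bm s},\gamma_{\bm s})\leq\delta$ for every eigenbasis and every $k$-tuple $\bm s$ of distinct indices in $\{2,\dots,N\}$.
\end{corollary}

\begin{corollary}\label{c:indep}
Fix $d\geq3$, $k,r\geq1$ and a bounded Lipschitz function $f$. Choose $\bu_2,\dots,\bu_N$ according to Haar measure within each eigenspace of $H|_{\bm1^\perp}$, and condition $\varphi(o)$ to be a fixed vertex. Then, uniformly over $k$-tuples $\bm s$ of distinct indices in $\{2,\dots,N\}$, which may depend on the spectrum,
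\[
\bE\,\Big|\bE\big[f(X_{\bm s})\,\big|\,\lambda_1,\dots,\lambda_N\big]-\int f\,\mathrm d\gamma_{\bm s}\Big|\longrightarrow0.
\]
\end{corollary}

\begin{remark}
For a simple eigenvalue, the Haar choice is a random sign. Taking $\bm s=(2,\dots,k+1)$ in Corollary \ref{c:indep} and using the edge universality of \cite{HMY}, we recover \cite[Theorem 1.1]{HHY}. The conditioning here is on the entire spectrum. For $d=3$ the probability in Theorem \ref{t:main} is also optimal up to the factor $N^\varepsilon$, since a localized eigenvector occurs with probability at least $c/N$; see \cite[Section 1.3]{HY}.
\end{remark}

\begin{remark}
The rate $N^{-1/2+\varepsilon}$ is proved for polynomial observables. It is natural to expect it also for Lipschitz functions and for distribution functions, but we do not prove this: Corollary \ref{c:wave} has no rate. The lower bound in Proposition \ref{p:optimal} concerns tuples of eigenvectors, and says nothing about one prescribed eigenvector.
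\end{remark}

\subsection{Proof ideas}

Away from the edge, a single switching of edges is expected to change an eigenvector by an amount of order one. We therefore work with the Green's function $G^\perp(z)$ of $H$ on $\bm1^\perp$, at height $\Im z=N^{-1+\fc}$ for a small $\fc>0$, and return to eigenvectors by positivity. For the third moments $T_{s_1s_2s_3}=\sqrt N\sum_i\bu_{s_1}(i)\bu_{s_2}(i)\bu_{s_3}(i)$, this is the identity
\begin{equation}\label{e:idea}
\sum_{s_1,s_2,s_3\geq2}T_{s_1s_2s_3}^2\prod_{n=1}^3\Im\frac1{N(\lambda_{s_n}-z_n)}=\frac1{N^2}\sum_{i,j}\prod_{n=1}^3\Im G^\perp_{ij}(z_n).
\end{equation}
Keeping one term on the left costs only $N^{3\fc}$. However, a typical bulk entry on the right has size $N^{-\fc/2}$, and we need the average to be nearly as small as $1/N$. This requires a cancellation to all orders in $N^{-\fc}$.

The cancellation comes from a symmetry. By Maxwell's characterization, a random variable $X$ with an independent copy $X'$ is a centered Gaussian exactly when $(X,X')$ is rotation invariant. In terms of moments, $(X+\ri X')^{n_+}(X-\ri X')^{n_-}$ must have mean zero whenever the \emph{charge} $n_+-n_-$ is nonzero. We accordingly sample neighborhoods in independent pairs, called nodes, and assign a charge to each node in a product of Green's function entries.

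We then apply the same local resampling to both neighborhoods of a charged node. The perturbation of $H$ has the form $V\otimes I_2$, so it commutes with rotations, and every term of the resolvent expansion conserves the total charge. In the leading term, the value at the center is a sum over $\mu$ random edges with weights of size $\mu^{-1/2}$. An edge that carries charge must occur at least three times, so this term contracts by a factor $\mu^{-1/2}$. The other terms contain more small factors and are handled by induction. The errors come from sampled vertices that lie near each other or near a short cycle. Such an event has probability $N^{-1+\OO(\fc)}$ and involves at most two nodes. Each charged node therefore contributes a factor $N^{-1/2+\OO(\fc)}$.

Several ingredients are borrowed. Local resampling comes from \cite{BHY,HY}, and the expansion around the Green's function of a switched forest from \cite{HMY}. Its leading term is the Poisson kernel formula used at the edge in \cite{HHY}. Complex combinations of independent copies are a classical way to isolate cumulants \cite{Good}, and repeated expansion at an unmatched index is familiar for Wigner matrices \cite{SX}. Rotations of eigenvector coordinates also appear in \cite{HHW,OAI}, where the invariance is deduced from Gaussianity and used to study eigenvalues. We prove the invariance directly and deduce Gaussianity from it.

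\subsection{Outline of the Paper}

Section \ref{s:prelim} records the local law and the form of local resampling that we need. In Section \ref{s:waves} we state the main estimate, Proposition \ref{p:charge}, and derive all the results above. Section \ref{s:charge} proves that proposition. Two elementary lemmas on graphs are proved in Appendix \ref{a:graph}.

\subsection{Notation}

We write $X\lesssim Y$ or $X=\OO(Y)$ if $|X|\leq\fC Y$, and $X\pl Y$ if $|X|\leq(\log N)^{\fC}Y$, for $N$ large enough. The constant $\fC$ may depend on $d$, on $\fc$, and on fixed combinatorial data such as radii and numbers of factors. It never depends on the graph or on spectral parameters. An event has \emph{overwhelming probability} if its complement has probability $\OO(N^{-\fC})$ for every $\fC$. Neighborhoods in a graph are induced subgraphs. The symbol $\top$ denotes transposition without complex conjugation.

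\section{Preliminaries}\label{s:prelim}

We fix a sufficiently small $\fc>0$ and set
\[
\fR=\frac\fc4\log_qN,\qquad\theta=N^{-1/2+5\fc},\qquad
\bfD=\{z\in\mathbb C:|\Re z|\leq d,\ N^{-1+\fc}\leq|\Im z|\leq1\}.
\]

\subsection{Green's Function Estimates}

Let $G(z)=(H-z)^{-1}$ and
\[
G^\perp(z)=G(z)-\frac{\bm1\bm1^\top}{N(\lambda_1-z)}=\sum_{s\geq2}\frac{\bu_s\bu_s^\top}{\lambda_s-z}.
\]
Thus $G^\perp\bm1=0$ and $(H-z)G^\perp=I-\bm1\bm1^\top/N$. For nonreal $z$, let $\msc(z)$ be the root of $m^2+zm+1=0$ with $|m|<1$, and put $m_d=\msc/(1-\msc^2/q)$. The Green's function of the normalized adjacency operator of $\cX$ is \cite[Proposition 2.2]{HY}
\begin{equation}\label{e:tree}
P_{xy}(z)=m_d(z)\Big(-\frac{\msc(z)}{\sqrt q}\Big)^{\dist(x,y)},\qquad\text{so that}\qquad|P_{xy}(z)|\leq2q^{-\dist(x,y)/2}.
\end{equation}

Let $\omega_d\geq1$ be the integer of \cite[Definition 2.6]{HY}. Let $\oOmega$ be the set of graphs in which every radius-$\fR$ ball has at most $\omega_d$ independent cycles, and at most $N^\fc$ of these balls contain a cycle. We use the following consequence of the local law. The full statement is also reproduced in \cite[Theorem 2.12]{HHY}; see the comment following it for part (i).

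\begin{theorem}[{\cite[Proposition 2.1 and Theorem 4.2]{HY}}]\label{t:local}
We have $\bP(\oOmega)=1-\OO(N^{-(1-\fc)\omega_d})$. There is $\fb\in(0,\fc)$ such that, conditioned on $\oOmega$, the following hold with overwhelming probability, for all $z\in\bfD$ and $i,j\in\qq N$.
\begin{enumerate}
\item[(i)] $|\Im G_{ii}(z)|\lesssim1$.
\item[(ii)] If the radius-$\fR/100$ neighborhood of $\{i,j\}$ is a forest, in which $i$ and $j$ have distance $n$, then $|G_{ij}(z)-m_d(z)(-\msc(z)/\sqrt q)^n|\lesssim N^{-\fb}$. For $n=\infty$ the subtracted term is zero.
\end{enumerate}
\end{theorem}

We also need to count cycles at a larger radius. The proof is in Appendix \ref{a:graph}.

\begin{lemma}\label{l:cycles}
With overwhelming probability, at most $N^{9\fc}$ vertices have a radius-$6\fR$ ball that is not a tree.
\end{lemma}

Let $\Omega\subset\oOmega$ be the set of graphs that satisfy the conclusions of Theorem \ref{t:local} and Lemma \ref{l:cycles}. Then, for every $\fC>0$,
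\begin{equation}\label{e:Omega}
\bP(\Omega)=1-\OO(N^{-1+\fc}),\qquad\bP(\oOmega\setminus\Omega)=\OO(N^{-\fC}).
\end{equation}

For $z=E+\ri\eta\in\bfD$, let $\bfD(z)\subset\bfD$ consist of the $\OO(\log N)$ points $E+\ri2^n|\eta|$ with $n\geq0$ and $2^n|\eta|\leq1$. For $\lambda\in[-d,d]$ we have
\begin{equation}\label{e:dyadic}
\frac1{|\lambda-z|}\lesssim\sum_{w\in\bfD(z)}\Im\frac1{\lambda-w}.
\end{equation}
Indeed, the highest $w\in\bfD(z)$ with $\Im w\leq|\lambda-z|$ satisfies $\Im w\gtrsim|\lambda-z|$ and $|\lambda-w|^2\leq2|\lambda-z|^2$. Combining \eqref{e:dyadic} with Theorem \ref{t:local}(i) and the Cauchy--Schwarz inequality gives, on $\Omega$ and for $z\in\bfD$,
\begin{equation}\label{e:logbound}
\max_i\sum_{s}\frac{\bu_s(i)^2}{|\lambda_s-z|}\lesssim\log N,\qquad\max_{i,j}|G^\perp_{ij}(z)|\lesssim\log N.
\end{equation}

\subsection{Local Resampling}

Let $\cF$ be a fixed finite forest with degrees at most $d$. Attach $d-\deg_\cF(x)$ infinite $q$-ary trees to each vertex $x$. This produces a disjoint union of copies of $\cX$, and we let $\bfP(z)$ be the restriction of its Green's function to $\cF$. The entries of $\bfP$ are given by \eqref{e:tree} within a component and vanish between components.

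\begin{definition}
Let $\varphi:\cF\to\cG$ be a graph homomorphism. The vertices and edges in its image are called \emph{marked}. We say that $\varphi$ is \emph{separated} if it is injective, and no non-backtracking walk of length between $1$ and $5\fR$ has marked endpoints and uses only unmarked edges. The two endpoints of the walk are allowed to coincide.
\end{definition}

Separation depends only on the marked vertices and the unmarked edges. It is therefore preserved exactly when the marked edges are rearranged. This gives the following lemma, also proved in Appendix \ref{a:graph}.

\begin{lemma}\label{l:switch}
The following hold for $N$ large enough.
\begin{enumerate}
\item[(i)] If $\cG\in\Omega$ and $\varphi$ is separated, then $|G^\perp_{\varphi(x)\varphi(y)}(z)-\bfP_{xy}(z)|\lesssim N^{-\fb}$ for all $x,y\in\cF$ and $z\in\bfD$.
\item[(ii)] Let $\wt\cF$ be a forest with the same vertices and the same degrees as $\cF$. For separated $\varphi$, form $\wt\cG$ from $\cG$ by replacing the images of the edges of $\cF$ with those of $\wt\cF$. Then $(\cG,\varphi)\mapsto(\wt\cG,\varphi)$ is a bijection from the simple $d$-regular graphs with a separated map of $\cF$ onto those with a separated map of $\wt\cF$. Moreover, $\cG\in\oOmega$ if and only if $\wt\cG\in\oOmega$.
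\end{enumerate}
\end{lemma}

Finally, the restriction of a random covering to a finite subtree $\cT\subset\cX$ is uniform among the locally injective homomorphisms $\cT\to\cG$. The number of these homomorphisms depends only on $N$, $d$ and the isomorphism type of $\cT$. In particular, each $\varphi(x)$ is a uniform vertex, and the law of $\varphi$ is invariant under automorphisms of $\cX$.

\section{Gaussian Waves and Eigenvector Moments}\label{s:waves}

\subsection{Diagrams and Charges}

A \emph{node} $v$ carries two independent random coverings $\varphi_{v,1},\varphi_{v,2}$. Different nodes are independent, and $\av\cdot$ now averages over all of them. A \emph{leg} is a triple $\sa=(v,x,\sigma)$ consisting of a node, a position $x\in\cX$ and a sign $\sigma\in\{\pm1\}$. To it we attach the vector
\[
\be_\sa=\frac1{\sqrt2}\big(\be_{\varphi_{v,1}(x)}+\ri\sigma\,\be_{\varphi_{v,2}(x)}\big)\in\mathbb C^N,
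\]
where $\be_i$ are the coordinate vectors. For legs $\sa=(v,x,\sigma)$ and $\sbb=(w,y,\tau)$, and $z\in\bfD$, define
\begin{equation}\label{e:Delta}
\Delta_{\sa\sbb}(z)=\be_\sa^\top G^\perp(z)\be_\sbb-\bm1(v=w,\ \sigma=-\tau)P_{xy}(z).
\end{equation}
Taking the complex conjugate of \eqref{e:Delta} reverses both signs and replaces $z$ by $\bar z$. On $\Omega$ we have $\Delta_{\sa\sbb}(z)\pl1$, by \eqref{e:logbound}.

\begin{definition}
A \emph{diagram} $\Gamma$ is a finite list of \emph{lines} $(\sa,\sbb,z)$ with $z\in\bfD$, repetitions being allowed. We also write $\Gamma$ for the product of the corresponding $\Delta_{\sa\sbb}(z)$. A line with both legs at the same node is a \emph{loop}. The diagram has \emph{radius at most $r$} if all positions lie in $\cB_r$. The \emph{charge} of a node is the sum of the signs of its legs, counted with multiplicity. A node is \emph{charged} if this sum is nonzero.
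\end{definition}

The following is our main estimate. It is proved in Section \ref{s:charge}.

\begin{proposition}\label{p:charge}
Fix an even integer $p\geq0$ and integers $D\geq0$, $r\geq1$. Uniformly over diagrams $\Gamma$ with $D$ lines, radius at most $r$ and at least $p$ charged nodes,
\[
\bE\big[\bm1_\Omega\av\Gamma\big]\pl\theta^p.
\]
\end{proposition}

To use it, we associate a norm with each node $v$ of a diagram. Let $\Lambda_v$ be the product of the loops at $v$. Let $\sa_1,\dots,\sa_k$ be the remaining legs at $v$, and let $z_1,\dots,z_k$ be the spectral parameters of their lines. For $s_1,\dots,s_k\geq2$, put
\begin{equation}\label{e:norm}
t_v(s_1,\dots,s_k)=\Lambda_v\prod_{j=1}^k\frac{\bu_{s_j}^\top\be_{\sa_j}}{|\lambda_{s_j}-z_j|^{1/2}},\qquad
\|v\|^2=\sum_{s_1,\dots,s_k\geq2}\big|\av{t_v(s_1,\dots,s_k)}\big|^2.
\end{equation}
The number $\|v\|$ is determined by the graph and the data at $v$. It does not change under rotations within eigenspaces, so it does not depend on the eigenbasis.

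\begin{lemma}\label{l:norm}
\begin{enumerate}
\item[(i)] On $\Omega$ we have $\|v\|\pl1$. If $J$ is a set of nodes and $\av\cdot_{J^c}$ averages only over the nodes outside $J$, then, uniformly in the coverings at $J$,
\[
\av\Gamma_{J^c}\pl\prod_{v\notin J}\|v\|.
\]
\item[(ii)] Suppose that Proposition \ref{p:charge} holds for some even $p\geq2$ and all $D,r$. Then $\bE[\bm1_\Omega\|v\|^p]\pl\theta^p$ for every charged node $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:logbound}, $\|t_v\|_{\ell^2}\pl1$ for every value of the coverings. Hence $\|v\|\pl1$. Insert the spectral decomposition of $G^\perp$ in each line that is not a loop, with one summation index per line. Since the nodes are independent,
\[
|\av\Gamma_{J^c}|\leq\sum_{\text{indices}}\ \prod_{v\in J}|t_v|\prod_{v\notin J}|\av{t_v}|.
\]
Each index occurs in exactly two factors. Applying the Cauchy--Schwarz inequality to one index at a time bounds the sum by the product of the $\ell^2$ norms of the factors. This proves (i).

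By \eqref{e:dyadic}, $\|v\|^2$ is at most a constant times the sum, over $w_j\in\bfD(z_j)$, of the nonnegative quantities
\[
Q=\sum_{s_1,\dots,s_k\geq2}\Big|\Big\langle\Lambda_v\prod_j\bu_{s_j}^\top\be_{\sa_j}\Big\rangle\Big|^2\prod_j\Im\frac1{\lambda_{s_j}-w_j}
=\Big\langle\Lambda_v\Lambda_{\bar v}\prod_j\be_{\sa_j}^\top\frac{G^\perp(w_j)-G^\perp(\bar w_j)}{2\ri}\be_{\bar\sa_j}\Big\rangle.
\]
Here $\bar v$ is an independent copy of $v$ with all signs reversed and with conjugated spectral parameters in its loops, and $\bar\sa_j$ are its legs. Both $v$ and $\bar v$ are charged. Taking $p/2$ independent copies of this pair expresses $Q^{p/2}$ as a bounded linear combination of averages of diagrams with $p$ charged nodes. Thus $\bE[\bm1_\Omega Q^{p/2}]\pl\theta^p$. There are $\OO((\log N)^k)$ choices of the $w_j$, and (ii) follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

We may assume $\varepsilon<1/2$. Choose $\fc$ so small that $(m+6)\fc<\varepsilon$, and put $\delta_N=N^{-1/2+(m+6)\fc}$. Given the indices and positions in \eqref{e:main}, let
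\[
X_j=\sqrt N\,\bu_{s_j}(\varphi(x_j)),
\]
and let $(X_j')$ be the same variables for an independent covering. All moments and cumulants below are taken with respect to $\av\cdot$.

\medskip\noindent\textit{Step 1.} We first bound the moments with nonzero charge. Consider the nodes $v$ without loops, with $k\leq m$ legs $(v,x_j,\sigma_j)$, where $x_j\in\cB_r$ and $\sum_j\sigma_j\neq0$, and with spectral parameters
\[
z_j\in\big(N^{-1}\mathbb Z\cap[-d,d]\big)+\ri N^{-1+\fc}.
\]
There are $\OO(N^m)$ choices of these data. Proposition \ref{p:charge}, Lemma \ref{l:norm}(ii) and Markov's inequality give $\bP(\Omega\cap\{\|v\|>N^\fc\theta\})\pl N^{-\fc p}$ for every even $p$. Taking $p$ large and using \eqref{e:Omega}, we find that with probability at least $1-N^{-1+\varepsilon}$ all these nodes satisfy $\|v\|\leq N^\fc\theta$. We work on this event from now on.

Given any eigenbasis and any $s_1,\dots,s_k$, choose the $z_j$ so that $|\lambda_{s_j}-z_j|\leq2N^{-1+\fc}$. Keeping a single term of the sum in \eqref{e:norm} yields
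\begin{equation}\label{e:charged}
\Big|\Big\langle\prod_{j=1}^k(X_j+\ri\sigma_jX_j')\Big\rangle\Big|\leq(4N^\fc)^{k/2}\|v\|\lesssim\delta_N\qquad\text{whenever }\sum_j\sigma_j\neq0.
\end{equation}

\medskip\noindent\textit{Step 2.} The first two moments are exact. We have $\av{X_j}=0$ because $\bu_{s_j}\perp\bm1$. The function
\[
y\mapsto N\av{\bu_s(\varphi(x))\bu_t(\varphi(y))}
\]
depends only on $\dist(x,y)$, by automorphism invariance. It solves the eigenvalue equation on $\cX$ with eigenvalue $\lambda_t$, and it equals $\delta_{st}$ at $y=x$. By \eqref{e:rho}, it is $\delta_{st}\rho_{\lambda_t}(\dist(x,y))$. Hence the $X_j$ have the same covariances as the $\Psi_{s_j}(x_j)$, and these are bounded by one.

\medskip\noindent\textit{Step 3.} For $B\subset\qq k$, let $\kappa_B$ be the joint cumulant of $(X_j)_{j\in B}$. We show by induction on $k\in\{3,\dots,m\}$ that $\kappa_{\qq k}=\OO(\delta_N)$, uniformly in the indices and positions. Cumulants are multilinear and additive over independent vectors. The moment-cumulant formula therefore gives
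\begin{equation}\label{e:cumulant}
\Big\langle\prod_{j=1}^k(X_j+\ri\sigma_jX_j')\Big\rangle=\sum_\pi\prod_{B\in\pi}\Big(1+\prod_{j\in B}\ri\sigma_j\Big)\kappa_B,
\end{equation}
where $\pi$ runs over the partitions of $\qq k$. If $k\not\equiv2\pmod4$, take all signs positive. If $k\equiv2\pmod4$, so that $k\geq6$, take exactly one sign negative. In either case $\sum_j\sigma_j\neq0$, and the coefficient of $\kappa_{\qq k}$ has modulus at least $\sqrt2$.

Partitions with a singleton contribute zero. A block of two equal signs has coefficient zero, and every partition into pairs contains such a block because $\sum_j\sigma_j\neq0$. Each remaining partition other than $\{\qq k\}$ has a block of size between $3$ and $k-1$, so it contributes $\OO(\delta_N)$ by induction. Comparing \eqref{e:cumulant} with \eqref{e:charged} proves the claim.

The moment-cumulant formula for $\av{X_1\cdots X_k}$ now reduces to the sum over pairings, up to $\OO(\delta_N)$. By Step 2 and Wick's formula, that sum is $\bE_\Psi\prod_j\Psi_{s_j}(x_j)$. This proves \eqref{e:main}.\qed

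\subsection{Optimality and Convergence in Law}

\begin{proof}[Proof of Proposition \ref{p:optimal}]
The first term in \eqref{e:main} is $T_{\bm s}=N^{k/2-1}\sum_i\prod_j\bu_{s_j}(i)$. Since $\sum_{s\geq2}\bu_s(i)\bu_s(i')=\delta_{ii'}-1/N$,
\[
\sum_{\bm s}T_{\bm s}^2=N^{k-2}\sum_{i,i'}\Big(\delta_{ii'}-\frac1N\Big)^k=(1+\oo(1))N^{k-1}.
\]
The Gaussian term is bounded, and it vanishes unless the indices can be matched in equal pairs. Its squares thus sum to $\OO(N^{k/2})=\oo(N^{k-1})$. The triangle inequality in $\ell^2$, followed by division by $(N-1)^{k/2}$, gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:wave}]
For $\bm\lambda\in[-d/\sqrt q,d/\sqrt q]^k$, let $\gamma^{\bm\lambda}$ be the law on $\cB_r$ of $k$ independent waves with these eigenvalues. We claim that there is an $m$ with the following property. If the moments of a probability measure $\nu$ up to order $m$ are within $1/m$ of those of some $\gamma^{\bm\lambda}$, then $W_p(\nu,\gamma^{\bm\lambda})\leq\delta$.

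Otherwise there are counterexamples $(\nu_m,\bm\lambda_m)$ for all $m$, and $\bm\lambda_m\to\bm\lambda$ along a subsequence. All moments of $\nu_m$ and of $\gamma^{\bm\lambda_m}$ then converge to those of $\gamma^{\bm\lambda}$. A Gaussian law is determined by its moments, so both sequences converge to $\gamma^{\bm\lambda}$ weakly and with all moments, and hence in $W_p$. This is a contradiction. Now apply Theorem \ref{t:main} with this $m$ and with $\varepsilon$ replaced by $\min\{\varepsilon,1/4\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:indep}]
Relabeling the vertices preserves the spectrum and the joint law of the graph and the eigenbasis. The conditional expectation is therefore unchanged if $\varphi(o)$ is made uniform, and then it equals $\bE[\int f\,\mathrm d\nu_{\bm s}\mid\lambda_1,\dots,\lambda_N]$. The supremum of $|\int f\,\mathrm d\nu_{\bm s}-\int f\,\mathrm d\gamma_{\bm s}|$ over $\bm s$ is bounded, and it tends to zero in probability by Corollary \ref{c:wave} with $p=1$.
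\end{proof}

\section{Estimates for Charged Diagrams}\label{s:charge}

We prove Proposition \ref{p:charge} by induction on $p$. The case $p=0$ follows from $\Delta_{\sa\sbb}\pl1$. Throughout this section, $p\geq2$ is even, and the proposition is assumed for all smaller even exponents and all $D,r$.

\subsection{Separating the Nodes}

Take a fixed finite set of nodes containing those of a diagram $\Gamma$. Assign to each node $v$ a fixed finite subtree $\cT_v\subset\cX$ that contains $o$ and the positions of the legs at $v$. Let $\cF$ be the disjoint union of the $\cT_v$, and let $2\cF$ consist of two copies of $\cF$. The coverings $\varphi_{v,1},\varphi_{v,2}$ restrict to a uniform locally injective homomorphism $\varphi:2\cF\to\cG$. Let $\chi$ be the indicator that $\varphi$ is separated.

We write a leg simply as $(x,\sigma)$ with $x\in\cF$. A matrix $M$ indexed by $\cF$ acts on $2\cF$ as $M\otimes I_2$. Define a symmetric matrix indexed by $2\cF$ by
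\[
\Delta(z)=\big(G^\perp_{\varphi(\xi)\varphi(\xi')}(z)\big)_{\xi,\xi'\in2\cF}-\bfP(z)\otimes I_2.
\]
The vectors $\bm f_\sigma=(1,\ri\sigma)^\top/\sqrt2$ satisfy
\begin{equation}\label{e:pm}
\bm f_\sigma^\top\bm f_\tau=\bm1(\sigma=-\tau),\qquad I_2=\bm f_+\bm f_-^\top+\bm f_-\bm f_+^\top.
\end{equation}
For any matrix $M$ indexed by $2\cF$, we put $M_{(x,\sigma)(y,\tau)}=(\be_x\otimes\bm f_\sigma)^\top M(\be_y\otimes\bm f_\tau)$. For $M=\Delta$ this agrees with \eqref{e:Delta}. By Lemma \ref{l:switch}(i),
\begin{equation}\label{e:small}
\|\Delta(z)\|\lesssim N^{-\fb}\qquad\text{if }\cG\in\Omega\text{ and }\chi=1.
\end{equation}
The next lemma allows us to insert or remove $\chi$.

\begin{lemma}\label{l:sep}
Let $p'\leq p$ be even. If $\Gamma$ has at least $p'$ charged nodes, then $\bE[\bm1_\Omega\av{(1-\chi)\Gamma}]\pl\theta^{p'}$.
\end{lemma}

\begin{proof}
Let $B_{vv}$ be the event that the restriction of $\varphi$ to $2\cT_v$ is not separated. For $v\neq w$, let $B_{vw}$ be the event that $\varphi(2\cT_v)$ and $\varphi(2\cT_w)$ are at distance at most $5\fR$. If none of these events occurs, then $\chi=1$. Conversely, suppose that $\varphi$ is injective and one of them occurs. Then some non-backtracking walk of length at most $5\fR$ joins two marked vertices and starts with an unmarked edge. Stopping it at its first return to a marked vertex shows that $\chi=0$. Hence
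\begin{equation}\label{e:incl}
\chi=\prod_{\{v,w\}}(1-\bm1_{B_{vw}}),
\end{equation}
where the product is over unordered pairs, including $v=w$.

Fix $\cG\in\Omega$, and call $\varphi_{v,1}(o),\varphi_{v,2}(o)$ the roots of $v$. For large $N$, the event $B_{vv}$ requires that the two roots are within distance $6\fR$, or that one of them has a radius-$6\fR$ ball that is not a tree. By Lemma \ref{l:cycles}, it has probability $\OO(\theta^2)$. For $v\neq w$, the event $B_{vw}$ requires a root of $w$ within distance $6\fR$ of a root of $v$. Given all nodes except $w$, it has probability $\OO(q^{6\fR}/N)=\OO(\theta^2)$.

Expanding \eqref{e:incl} writes $1-\chi$ as a signed sum of boundedly many indicators of nonempty intersections of the $B_{vw}$. Fix one intersection, and view its pairs $\{v,w\}$ as the edges of a graph on the set $J$ of nodes involved. Keep a spanning tree in each component with at least two nodes, and the event $B_{vv}$ in each component $\{v\}$. If $h$ events are kept, then $h\geq1$ and $2h\geq|J|$. Removing leaves one at a time shows that the intersection has probability $\OO(\theta^{2h})$.

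The intersection depends only on the nodes in $J$, so we may first average over the other nodes. By Lemma \ref{l:norm}(i), its contribution is
\[
\pl\theta^{2h}\,\bE\Big[\bm1_\Omega\prod_{v\notin J}\|v\|\Big].
\]
If $2h\geq p'$, we use $\|v\|\pl1$ and are done. Otherwise, keep $p'-2h$ charged nodes outside $J$, and use $\|v\|\pl1$ for the rest. Since $p'-2h$ is even and smaller than $p$, Lemma \ref{l:norm}(ii) applies with this exponent. H\"older's inequality then bounds the expectation by $\theta^{p'-2h}$, up to logarithms.
\end{proof}

\subsection{Green's Function of Switched Graphs}\label{s:switched}

Let $\Gamma$ have radius at most $r$, let $v$ be one of its nodes, and fix $\ell\geq r$. Take $\cT_v=\cB_{\ell+1}$, and $\cT_w=\cB_r$ for the other nodes $w$ of $\Gamma$. List the edges of $\cT_v$ that leave $\cB_\ell$ as $\{l_\alpha,a_\alpha\}$, where $a_\alpha$ is the leaf and $\alpha\in\qq\mu$, $\mu=dq^\ell$. For each $\alpha$ add a new node, also called $\alpha$. Its tree $\cT_\alpha$ is a single edge at the root of $\cX$, and we denote it by $\{b_\alpha,c_\alpha\}$. We call $v$ together with the new nodes the \emph{cluster}.

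Let $\cF$ be the resulting forest. Define $\wt\cF$ by the switchings
\[
\{l_\alpha,a_\alpha\},\ \{b_\alpha,c_\alpha\}\quad\longrightarrow\quad\{l_\alpha,c_\alpha\},\ \{b_\alpha,a_\alpha\},\qquad\alpha\in\qq\mu.
\]
Exchanging each $a_\alpha$ with $c_\alpha$ is an isomorphism from $\cF$ to $\wt\cF$, and it fixes the positions of all legs of $\Gamma$. When $\chi=1$, we perform the switchings in both copies of $\cF$ and obtain a graph $\wt\cG$. Let $\wt\bfP$, $\wt\Delta$ and $\wt\Gamma$ be defined from $\wt\cF$, $\wt\cG$ and the same map $\varphi$.

Apply Lemma \ref{l:switch}(ii) to $2\cF$ and $2\wt\cF$. These forests are isomorphic by a map that fixes the legs, and they have the same number of locally injective homomorphisms into every $d$-regular graph. Therefore
\[
\bE[\bm1_{\oOmega}\av{\chi\Gamma}]=\bE[\bm1_{\oOmega}\av{\chi\wt\Gamma}].
\]
Every line is deterministically $\OO(N)$. By \eqref{e:Omega}, we conclude that for every $\fC>0$,
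\begin{equation}\label{e:exchange}
\bE[\bm1_\Omega\av{\chi\Gamma}]=\bE[\bm1_\Omega\av{\chi\wt\Gamma}]+\OO(N^{-\fC}).
\end{equation}

The difference between the normalized adjacency matrices of $\wt\cF$ and $\cF$ is
\begin{equation}\label{e:V}
V=\frac1{\sqrt q}\sum_{\alpha}\Big((\be_{l_\alpha}-\be_{b_\alpha})(\be_{c_\alpha}-\be_{a_\alpha})^\top+(\be_{c_\alpha}-\be_{a_\alpha})(\be_{l_\alpha}-\be_{b_\alpha})^\top\Big).
\end{equation}
Put $U=I-\wt\bfP V$ and $W=VU$. These matrices are deterministic, and they are bounded uniformly in $z$ by \eqref{e:tree}. Both $U-I$ and $W$ vanish unless the row and the column belong to the cluster.

We define a matrix $U_0$ through the rows that will be needed. If $x\in\cT_w$ for a node $w$ outside the cluster, the row $x$ of $U_0$ is $\be_x^\top$. If $x\in\cB_r\subset\cT_v$, it is
\begin{equation}\label{e:U0}
(U_0)_{x\,\cdot}=-\frac1{\sqrt q}\sum_\alpha\big(P_{xl_\alpha}\be_{c_\alpha}-P_{xa_\alpha}\be_{b_\alpha}\big)^\top.
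\end{equation}
Thus $U_0$ moves a leg from $v$ to one of the new nodes and keeps its sign.

\begin{lemma}\label{l:expand}
Let $\cG\in\Omega$, $\chi=1$ and $z\in\bfD$. Then
\begin{equation}\label{e:series}
\wt\Delta=\sum_{n\geq0}(-1)^nU(\Delta W)^n\Delta U^\top,
\end{equation}
and the $n$-th term has norm at most $(\fC N^{-\fb})^{n+1}$. Moreover, for legs $\sa,\sbb$ of $\Gamma$,
\begin{equation}\label{e:poisson}
(U\Delta U^\top)_{\sa\sbb}=(U_0\Delta U_0^\top)_{\sa\sbb}+\beta_{\sa\sbb},
\end{equation}
where $\beta_{\sa\sbb}=\OO(1/N)$ depends neither on $\cG$ nor on $\varphi$.
\end{lemma}

\begin{proof}
The forests $\cF$ and $\wt\cF$ have the same degrees, so their infinite extensions differ by $V$. The resolvent identity gives $\bfP-\wt\bfP=\bfP V\wt\bfP=\wt\bfP V\bfP$. Consequently
\[
(I+\bfP V)\wt\bfP=\bfP,\qquad U(I+\bfP V)=I,\qquad U^\top=I-V\wt\bfP.
\]
Since $(\wt H-H)\bm1=0$, we also have $G^\perp-\wt G^\perp=G^\perp(\wt H-H)\wt G^\perp$. On the marked vertices $\wt H-H$ is $V\otimes I_2$, and it vanishes elsewhere. Restricting to the marked vertices, we obtain
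\[
\big(I+(\bfP+\Delta)V\big)(\wt\bfP+\wt\Delta)=\bfP+\Delta.
\]
Cancel $\bfP$ and multiply by $U$ on the left. This gives $\wt\Delta=U\Delta U^\top-U\Delta V\wt\Delta$. By \eqref{e:small}, we can iterate this identity, and \eqref{e:series} follows.

Let $x\in\cB_r\subset\cT_v$. We have $\wt\bfP_{xl_\alpha}=P_{xl_\alpha}$, $\wt\bfP_{xc_\alpha}=P_{xa_\alpha}$ and $\wt\bfP_{xa_\alpha}=\wt\bfP_{xb_\alpha}=0$. Hence \eqref{e:V} and \eqref{e:U0} give
\[
(U-U_0)_{x\,\cdot}=\be_x^\top+\frac1{\sqrt q}\sum_\alpha\big(P_{xl_\alpha}\be_{a_\alpha}-P_{xa_\alpha}\be_{l_\alpha}\big)^\top=\sum_{y\in\cB_\ell}P_{xy}(H_\cF-z)_{y\,\cdot}.
\]
Here $H_\cF$ is the normalized adjacency matrix of $\cF$. The last equality is the equation $P(H_\cX-z)=I$ on the tree, with the terms $y=a_\alpha$ moved to the other side.

A vertex $y\in\cB_\ell$ has all its $d$ neighbors in $\cF$, and $\varphi$ is injective. The identity $(H-z)G^\perp=I-\bm1\bm1^\top/N$ therefore shows that, in either copy, every entry in the row $y$ of $(H_\cF-z)\Delta$ equals $-1/N$. So the row $x$ of $(U-U_0)\Delta$ is deterministic and $\OO(1/N)$. Outside the cluster the rows of $U$ and $U_0$ agree. Now \eqref{e:poisson} follows from
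\[
U\Delta U^\top-U_0\Delta U_0^\top=(U-U_0)\Delta U^\top+U_0\big((U-U_0)\Delta\big)^\top.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{p:charge}}

Let $M(D,r)$ be the supremum of $|\bE[\bm1_\Omega\av\Gamma]|$ over diagrams with $D$ lines, radius at most $r$ and at least $p$ charged nodes. It is zero if there are no such diagrams, and it is finite for each $N$. Up to the names of the nodes and the spectral parameters, there are finitely many such diagrams. We prove $M(D,r)\pl\theta^p$ for all $r\geq1$ by downward induction on $D$, in four steps.

\medskip\noindent\textit{Step 1.} Let $D_0=\lceil p/\fb\rceil$. If $D\geq D_0$, then \eqref{e:small} gives $\chi\Gamma=\OO(N^{-p})$ on $\Omega$. Lemma \ref{l:sep} then shows that $M(D,r)\pl\theta^p$.

From now on $D<D_0$, and we assume that $M(D',r')\pl\theta^p$ for all $D'>D$ and all $r'$. Take a diagram $\Gamma$ in the supremum defining $M(D,r)$, and a charged node $v$ of $\Gamma$. We resample at $v$ as in Section \ref{s:switched}, with a constant $\ell\geq r$ that depends only on $d,D,r$ and is chosen in Step 4. By Lemma \ref{l:sep} and \eqref{e:exchange}, it suffices to estimate $\bE[\bm1_\Omega\av{\chi\wt\Gamma}]$.

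\medskip\noindent\textit{Step 2.} Substitute \eqref{e:series} into each line of $\wt\Gamma$. Discarding the terms with $n>D_0$ costs $\OO(N^{-p})$. By \eqref{e:pm}, the $n$-th term for a line with legs $(x,\sigma),(y,\tau)$ is $(-1)^n$ times
\begin{equation}\label{e:path}
\sum U_{xx_0}U_{yy_{n+1}}\prod_{j=1}^nW_{y_jx_j}\prod_{j=0}^n\Delta_{(x_j,\sigma_j)(y_{j+1},-\sigma_{j+1})}.
\end{equation}
The sum is over $x_0,\dots,x_n,y_1,\dots,y_{n+1}\in\cF$ and signs $\sigma_1,\dots,\sigma_n$, with $\sigma_0=\sigma$ and $\sigma_{n+1}=-\tau$.

A factor $U$ leaves a leg outside the cluster in place. It moves a leg inside the cluster to another position in the cluster, with the same sign. A factor $W$ adds two legs of opposite signs, both in the cluster. So each resulting diagram has the same charges as $\Gamma$ outside the cluster, and its total charge on the cluster equals the charge of $v$ in $\Gamma$. Some node of the cluster is therefore charged, and the diagram has at least $p$ charged nodes.

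If some line uses a term with $n\geq1$, the resulting diagrams have more than $D$ lines and radius at most $\ell+1$. There are boundedly many of them, with bounded deterministic coefficients. We remove $\chi$ by Lemma \ref{l:sep} and apply the induction hypothesis on $D$. Their total contribution is $\pl\theta^p$.

\medskip\noindent\textit{Step 3.} It remains to consider $n=0$ in every line. We expand the product using \eqref{e:poisson}. Deleting a line changes the charges of at most two nodes, and applying $U_0$ does not decrease the number of charged nodes. A term containing $h\geq1$ of the constants $\beta_{\sa\sbb}$ is thus $\OO(N^{-h})$ times a bounded linear combination of diagrams with at least $p'=\max\{p-2h,0\}$ charged nodes. By Lemma \ref{l:sep} and the induction hypothesis on $p$, it contributes $\pl N^{-h}\theta^{p'}\leq\theta^p$.

The last term is
\[
\Gamma_0=\prod_{(\sa,\sbb,z)\in\Gamma}(U_0\Delta U_0^\top)_{\sa\sbb}(z).
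\]
It is a linear combination of diagrams with at least $p$ charged nodes, so we may remove $\chi$ once more. We have shown that
\begin{equation}\label{e:reduce}
\bE[\bm1_\Omega\av\Gamma]-\bE[\bm1_\Omega\av{\Gamma_0}]\pl\theta^p.
\end{equation}

\medskip\noindent\textit{Step 4.} Suppose that $v$ has $k$ legs in $\Gamma$, so that $1\leq k\leq2D$. By \eqref{e:U0}, a term of $\Gamma_0$ is specified by sending these legs to new nodes $\alpha_1,\dots,\alpha_k\in\qq\mu$, and choosing one of the two positions $b_{\alpha_j},c_{\alpha_j}$ for each leg. By \eqref{e:tree}, its coefficient is at most $(K\mu^{-1/2})^k$, where $K$ depends only on $d$ and $r$. The diagram has $D$ lines, radius at most $r$ and at least $p$ charged nodes. Its expectation is therefore bounded by $M(D,r)$.

Two kinds of terms vanish exactly. If a node has only one leg $\sa$, then $\av{\be_\sa}$ is a multiple of $\bm1$. If it has exactly two legs $\sa,\sa'$ and both have the sign $\sigma$, then
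\[
\av{\be_\sa\be_{\sa'}^\top}=\frac{\ri\sigma}{N^2}\bm1\bm1^\top,
\]
because the two coverings are independent and have the same law. In both cases the lines at this node carry no subtraction in \eqref{e:Delta}. Since $G^\perp\bm1=0$, the average over this node is zero.

In every other term, each new node that is used has at least two legs. One of them is charged, and so has at least three. Thus $\alpha_1,\dots,\alpha_k$ take at most $(k-1)/2$ distinct values, and there are at most $2^kk^k\mu^{(k-1)/2}$ such terms. It follows that
\[
|\bE[\bm1_\Omega\av{\Gamma_0}]|\leq(2kK)^k\mu^{-1/2}M(D,r).
\]
Choose $\ell$ so large that $(2kK)^k\mu^{-1/2}\leq1/2$ for all $k\leq2D$. Taking the supremum over $\Gamma$ in \eqref{e:reduce} gives
\[
M(D,r)\leq\tfrac12M(D,r)+(\log N)^{\fC}\theta^p.
\]
Hence $M(D,r)\pl\theta^p$, which completes both inductions.\qed

\appendix
\section{Proofs of Lemmas \ref{l:cycles} and \ref{l:switch}}\label{a:graph}

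\begin{proof}[Proof of Lemma \ref{l:cycles}]
We use the pairing model, which produces a simple graph with probability bounded away from zero \cite{Bol}. A cycle of length $j$ is specified by $j$ pairs of half-edges, in at most $(Ndq)^j$ ways. Any $K\leq dN/4$ prescribed disjoint pairs are all present with probability at most $(2/(dN))^K$. Let $n=\lceil N^{7\fc}\rceil$. Since $(2q)^{13\fR}\leq N^{13\fc/2}$, the expected number of families of $n$ vertex-disjoint cycles of length at most $13\fR$ is at most
\[
\frac1{n!}\Big(\sum_{j\leq13\fR}(2q)^j\Big)^n\leq\Big(\frac{2eN^{13\fc/2}}{n}\Big)^n\leq e^{-n}
\]
for large $N$. So, with overwhelming probability, a maximal vertex-disjoint family of such cycles has fewer than $n$ members. A radius-$6\fR$ ball that is not a tree contains a cycle of length at most $12\fR+1$, and this cycle meets the family. The number of centers of such balls is therefore $\OO(n\fR q^{6\fR})$, which is at most $N^{9\fc}$ for large $N$.
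\end{proof}

\begin{proof}[Proof of Lemma \ref{l:switch}]
Let $\varphi$ be separated, and let $\mathcal K$ be the radius-$2\fR$ neighborhood of the marked vertices. For each unmarked vertex of $\mathcal K$, choose an edge leading one step closer to the marked set. These edges and the marked edges form a spanning forest of $\mathcal K$, with one component for each component of $\cF$. Any further edge of $\mathcal K$, together with the chosen paths from its endpoints, would give a walk of length at most $4\fR+1\leq5\fR$ that violates separation. Thus $\mathcal K$ is this forest.

For $x,y\in\cF$, the radius-$\fR/100$ neighborhood of $\{\varphi(x),\varphi(y)\}$ is therefore a forest. For large $N$, the distance between $\varphi(x)$ and $\varphi(y)$ in it is $\dist_\cF(x,y)$, finite or not. Part (i) follows from Theorem \ref{t:local}(ii) and $|G_{ij}-G^\perp_{ij}|\leq N^{-\fc}$.

No unmarked edge joins two marked vertices, so $\wt\cG$ is simple. It is $d$-regular because $\cF$ and $\wt\cF$ have the same degrees. The marked vertices and the unmarked edges are unchanged, so $\varphi$ is a separated map of $\wt\cF$ into $\wt\cG$. Exchanging the roles of the two forests gives the inverse map. The distance from a vertex to the marked set is the same in $\cG$ and $\wt\cG$. If it exceeds $\fR$, the radius-$\fR$ ball around the vertex is the same in both graphs. Otherwise this ball is a tree in both graphs, by the first paragraph. Hence $\cG\in\oOmega$ if and only if $\wt\cG\in\oOmega$.
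\end{proof}

\end{document}
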